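\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Laz}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\cd}{\mathrm{cd}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}

\begin{document}

\title{Tsen--Lang theory and Galois cohomology: the Higher Ax Theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of characteristic zero, and let $p$ be a prime. We prove that every hypersurface over $F$, of degree $d$ in more than $d^m$ variables, contains a subvariety whose function field kills no mod $p$ Galois cohomology class of degree at most $m$. No assumption is made on singularities. This extends Ax's conjecture, one prime at a time, from the condition $C_1$ to all the conditions $C_m$. We deduce that $F$ has a regular extension, of cohomological dimension at most $m$ and with property $C_m^0$, in which these classes survive for all primes at once. In particular, the implication `$\cd \leq m \Rightarrow C_m^0$', conjectured by Kato and Kuzumaki and known to be false, becomes true after an extension that kills no such class in any degree.
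\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $F$ be a field and let $m \geq 1$ be an integer. One says that $F$ is $C_m$ if every form over $F$, of degree $d$ in more than $d^m$ variables, has a non-trivial zero. This article is about the following statement.

\medskip
$(A_m)$: A non-trivial zero of such a form can always be adjoined to $F$, without killing any Galois cohomology class of degree at most $m$.
\medskip

In characteristic zero, an extension of $F$ is injective on $H^1$ for all finite Galois modules if and only if it is regular. Hence $(A_1)$ says that a hypersurface of degree $d \leq n$ in $\P^n$ contains a geometrically irreducible subvariety. This is a conjecture of Ax \cite{A2}. It was proved in characteristic zero by Koll\'ar \cite{Ko}, and refined by Hogadi and Xu \cite{HX}.

For general $m$, the statement belongs to the comparison between Diophantine and cohomological dimensions. Ax showed that a field of cohomological dimension one need not be $C_1$ \cite{A1}. Kato and Kuzumaki then introduced the property $C_m^0$: over every finite extension of $F$, every hypersurface of degree $d$ in more than $d^m$ variables has a zero-cycle of degree one. They conjectured that it is equivalent to $\cd(F) \leq m$ \cite{KK}. This holds for many fields of arithmetic interest; see \cite{W} and \cite{GK}. It fails in general, by examples of Merkurjev \cite{Me1} and of Colliot-Th\'el\`ene and Madore \cite{CM}. A correct version, where hypersurfaces are replaced by homogeneous spaces, is given in \cite{IL}.

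These two counterexamples are towers of function fields, along which cohomology is killed while a chosen form stays anisotropic. Statement $(A_m)$ asks for a tower that does the opposite. The difficulty is that \textit{all} forms have to be treated, and that the generic point of a singular hypersurface may be the wrong point to adjoin. For instance, let $D$ be a central division algebra of prime degree. Cones over the hypersurface $\Nrd_D=0$ have as many variables as one likes, and their function fields split $D$.

We prove $(A_m)$ for every $m$, at any given prime (Theorem \ref{AxTh}). The bound is sharp at the prime $2$, and at all primes if $m \leq 2$. For zero-cycles in place of points, we treat all primes simultaneously (Theorem \ref{HullTh}). Two things are not proved here. For points, we do not know in general that one choice works for all primes, as it does in Koll\'ar's theorem. Nor do we answer Serre's question, whether $C_m$ implies $\cd \leq m$ \cite[II.4.5]{Se}. Both are discussed in section \ref{secnext}.

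From now on, all fields have characteristic zero, and the integer $m \geq 1$ is fixed. A point of a scheme is a scheme-theoretic point $x$, with residue field $F(x)$. For an integer $d \geq 1$ and a prime $p$, the largest power of $p$ dividing $d$ is denoted by $(d)_p$.

\section{The Higher Ax Theorem.}

Let $p$ be a prime. Consider forms of degrees $d_1,\ldots,d_s \geq 1$, in $N$ variables. We work under the condition
\begin{equation}\label{bound}
N > (d_1)_p^m + \ldots + (d_s)_p^m, \tag{$\ast_p$}
\end{equation}
which follows, for every $p$, from the Tsen--Lang condition $N > d_1^m+\ldots+d_s^m$.

\begin{thm}[The Higher Ax Theorem]\label{AxTh}
Let $X \subset \P^{N-1}_F$ be the zero scheme of forms of degrees $d_1,\ldots,d_s$, satisfying \eqref{bound}. There exists a point $x \in X$ with the following properties.
\begin{enumerate}
\item For all $1 \leq n \leq m$ and $j \in \Z$, the restriction maps
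\[ H^n(F,\mu_p^{\otimes j}) \longrightarrow H^n(F(x),\mu_p^{\otimes j}) \]
and
\[ H^n(F,\Q_p/\Z_p(n-1)) \longrightarrow H^n(F(x),\Q_p/\Z_p(n-1)) \]
are injective.
\item Let $T$ be a projective $F$-scheme of dimension $<p^m-1$. If all closed points of $T$ have degree divisible by $p$, then so do all closed points of $T_{F(x)}$.
\end{enumerate}
\end{thm}

\begin{rem}
For quadrics, item (1) is a consequence of \cite{OVV}, and item (2) is a form of Hoffmann's separation theorem \cite{Ho}. For smooth hypersurfaces of degree $p$, statements like (2) come from the degree formulas of Rost and Merkurjev \cite{Me2}. For smooth hypersurfaces of dimension at least $3$, the Brauer group of $F$ survives at the generic point, by the Lefschetz theorem for Picard groups. For $m \geq 2$, we know of no earlier result that covers arbitrary hypersurfaces.
\end{rem}

\begin{defi}
An extension $K/F$ is \emph{$m$-faithful} if it is regular, and if the restriction
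\[ H^n(L,\mu_\ell^{\otimes j}) \longrightarrow H^n(LK,\mu_\ell^{\otimes j}) \]
is injective for every finite extension $L/F$, every prime $\ell$, every $n \leq m$ and every $j \in \Z$. Here $LK$ stands for the field $L \otimes_F K$.
\end{defi}

\begin{thm}\label{HullTh}
Every field $F$ has an $m$-faithful extension $K$ with the following properties.
\begin{enumerate}
\item Let $L/K$ be finite and let $p$ be a prime. Every system of forms over $L$, satisfying \eqref{bound}, has a non-trivial zero in an extension of $L$ of degree prime to $p$. In particular, $K$ is $C_m^0$.
\item One has $\cd(K) \leq m$.
\end{enumerate}
\end{thm}

\begin{coro}\label{coromain}
\leavevmode
\begin{enumerate}
\item Assume $\cd(F) \leq m$. Then $F$ has a $C_m^0$ extension, that is $n$-faithful for all $n$.
\item Let $p$ be a prime. Every field $F$ embeds in a $C_m$ field $K_p$, such that $H^n(F,\mu_p^{\otimes j}) \to H^n(K_p,\mu_p^{\otimes j})$ is injective for all $n \leq m$ and $j \in \Z$.
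\item There exists a $C_m$ field of level $2^m$.
\end{enumerate}
\end{coro}

\begin{proof}
Let $K$ be given by Theorem \ref{HullTh}. It satisfies (1), because finite extensions of $F$ have no cohomology in degrees $>m$.

For (2), let $K_p$ be the fixed field of a pro-$p$-Sylow subgroup of the absolute Galois group of $K$. Restriction from $K$ to $K_p$ is injective on mod $p$ cohomology. A hypersurface over $K_p$, of degree $d$ in more than $d^m$ variables, is defined over a finite extension of $K$. Thus it has a zero-cycle of degree prime to $p$. Since the degrees of its closed points are powers of $p$, one of these points is rational.

For (3), apply (2) to $F=\Q$ and $p=2$. The symbol $(-1)^m$ is non-zero over $K_2$, so that the sum of $2^m$ squares, which is the corresponding Pfister form, is anisotropic. The sum of $2^m+1$ squares is isotropic, because $K_2$ is $C_m$.
\end{proof}

Theorem \ref{AxTh} is proved in section \ref{seconeprime}, and Theorem \ref{HullTh} in section \ref{secallprimes}. The point $x$ is selected by means of a characteristic number. Attaching to a projective scheme the cobordism classes of the smooth varieties that map to it, is an idea of Voevodsky and Rost, developed in \cite{LM}. The characteristic number used below is that of the $m$-th Morava $K$-theory, and the resulting notion of isotropy is the one studied by Vishik \cite{Vi}. For $m=1$, the Euler characteristic of the structure sheaf is used in a similar way in \cite{ELW} and \cite{W}.

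\section{Proof at one prime.}\label{seconeprime}

In this section, $p$ is a fixed prime. Set $q:=p^m$.

\subsection{Algebraic cobordism.}
Denote by $\Omega_*$ the algebraic cobordism of quasi-projective $F$-schemes, and by $\Laz$ the Lazard ring, graded by dimension. We use the following results of \cite{LM}; see especially Theorems 3.2.7, 4.3.7 and 4.4.7 there.

\begin{itemize}
\item[$(\Omega1)$] One has $\Omega_*(\Spec(F))=\Laz$. The class $[Y] \in \Laz$ of a smooth projective $F$-scheme is determined by its Chern numbers. In particular, it is unchanged by base-change along any field embedding $F \to E$. The ring $\Laz \otimes \Q$ is polynomial in the classes $[\P^n]$, $n \geq 1$, and the logarithm of the universal formal group law is $\sum_{n \geq 0} [\P^n] t^{n+1}/(n+1)$.

\item[$(\Omega2)$] On smooth schemes, graded by codimension, $\Omega^*$ is an oriented cohomology theory, whose formal group law is the universal one. It satisfies the projection formula, the projective bundle formula and the Whitney formula. One has $\Omega^c(W)=0$ for $c>\dim(W)$.

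\item[$(\Omega3)$] If $X \subset P$ is closed, with complement $U$, the sequence
\[ \Omega_*(X) \longrightarrow \Omega_*(P) \longrightarrow \Omega_*(U) \longrightarrow 0 \]
is exact.

\item[$(\Omega4)$] For each closed integral subscheme $Z \subset X$, choose a projective resolution of singularities $\tilde Z \to Z$. The classes $[\tilde Z \to X]$ generate the $\Laz$-module $\Omega_*(X)$. If $f:W' \to X$ is a projective, generically finite morphism of degree $e$ between smooth connected varieties, then $f_*(1)-e$ is an $\Laz$-linear combination of those $[\tilde Z \to X]$ for which $Z \neq X$.
\end{itemize}

\subsection{The Honda genus.}
The formal group law with logarithm
\[ \sum_{k \geq 0} \frac{t^{q^k}}{p^k} \]
has coefficients in $\Z_{(p)}$, and its $p$-series satisfies $[p](t) \equiv t^q \bmod p$; see \cite{Hon}.

\begin{defi}
Denote by $\Phi:\Laz \to \Z_{(p)}$ the ring homomorphism classifying this law, and by $\varphi:\Laz \to \F_p$ its reduction. For a quasi-projective $F$-scheme $X$, set
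\[ A(X):=\Omega_*(X) \otimes_{\Laz,\varphi} \F_p. \]
\end{defi}

For $Y$ smooth and projective of dimension $n$, denote by $s_n(Y) \in \Z$ the degree of the sum of the $n$-th powers of the Chern roots of its tangent bundle.

\begin{lem}\label{lemgenus}
Let $Y$ be a smooth projective $F$-scheme, of pure dimension $n$.
\begin{enumerate}
\item If $n=0$, then $\Phi([Y])$ is the degree of $Y$ over $F$.
\item If $0<n<q-1$, then $\Phi([Y])=0$.
\item If $n=q-1$, then $\Phi([Y])=s_n(Y)/p$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) is clear. Comparing logarithms gives $\Phi([\P^i])=0$ for $0<i<q-1$, and $\Phi([\P^{q-1}])=q/p$. Item (2) follows, since products of projective spaces span $\Laz \otimes \Q$. In item (3), both sides vanish on a product of two or more projective spaces of positive dimensions. They agree on $\P^{q-1}$, because $s_{q-1}(\P^{q-1})=q$.
\end{proof}

\subsection{Large schemes.}

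\begin{defi}
A projective $F$-scheme $X$ is \emph{$p$-large} if the push-forward
\[ A(X) \longrightarrow A(\Spec(F))=\F_p \]
is non-zero. Equivalently, there exists a morphism $Y \to X$, where $Y$ is a smooth projective connected $F$-variety such that $\varphi([Y]) \neq 0$.
\end{defi}

By $(\Omega4)$, one may then take $Y$ to be a resolution of a closed integral subscheme of $X$. A projective scheme with a rational point is $p$-large. So is any projective scheme that receives a morphism from a $p$-large one. If $X$ is $p$-large and $E/F$ is any extension, then $X_E$ is $p$-large over $E$ by $(\Omega1)$, and hence so is one of its connected components.

\begin{lem}\label{lemlarge}
Let $X \subset \P^{N-1}_F$ be the zero scheme of forms $f_1,\ldots,f_s$, whose degrees satisfy \eqref{bound}. Then $X$ is $p$-large.
\end{lem}

\begin{proof}
Set $P:=\P^{N-1}_F$ and $U:=P \setminus X$. By the projective bundle formula,
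\[ A(P)=\F_p[h]/(h^N), \]
where $h=c_1(\mathcal O(1))$. The element $h^{N-1}$ is the class of a rational point.

Write an integer $d \geq 1$ as $p^v d'$, with $d'$ prime to $p$. Then
\[ c_1(\mathcal O(d))=[d']\big([p^v](h)\big)=[d'](h^{q^v}), \]
which is the product of a unit by $h^{q^v}$. Observe that $q^v=(d)_p^m$. The top Chern class of the vector bundle $\mathcal V:=\bigoplus_{i=1}^s \mathcal O(d_i)$ is therefore
\[ c_s(\mathcal V)=u h^M, \qquad u \in A(P)^\times, \quad M:=\sum_{i=1}^s (d_i)_p^m \leq N-1. \]
Over $U$, the section $(f_1,\ldots,f_s)$ of $\mathcal V$ vanishes nowhere. By the Whitney formula, $c_s(\mathcal V)$ restricts to zero in $A(U)$. So does its multiple $h^{N-1}$. The sequence $(\Omega3)$ remains exact after tensoring with $\F_p$. Hence $h^{N-1}$ is the push-forward of an element of $A(X)$. The image of that element in $A(\Spec(F))$ is $1$.
\end{proof}

\begin{rem}
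The proof takes place on $P$ and on $U$, which are smooth. This is why $X$ may be singular, reducible, or of excess dimension.
\end{rem}

\begin{lem}\label{lemsep}
Let $W$ be a smooth projective connected $F$-variety, which is $p$-large. Let $T$ be a projective $F$-scheme of dimension $<q-1$. If $T_{F(W)}$ has a closed point of degree prime to $p$, then so does $T$.
\end{lem}

\begin{proof}
Take a closed point of $T_{F(W)}$, of degree $e$ prime to $p$. Let $W'$ be a resolution of its closure in $W \times T$. The projection $f:W' \to W$ is generically finite of degree $e$. By $(\Omega4)$, the element $f_*(1)-e$ is an $\Laz$-linear combination of classes of positive codimension. Each of these is nilpotent, by $(\Omega2)$. Thus $f_*(1)$ is invertible in the commutative ring $A(W)$. For every $a \in A(W)$, the projection formula gives
\[ a=f_*f^*\big(a \cdot f_*(1)^{-1}\big). \]
Hence $f_*:A(W') \to A(W)$ is onto, and $W'$ is $p$-large. Since $W'$ maps to $T$, the scheme $T$ is $p$-large as well.

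Consequently, there is a closed integral subscheme $Z \subset T$ with $\varphi([\tilde Z]) \neq 0$. As $\dim(Z)<q-1$, Lemma \ref{lemgenus} shows that $Z$ is a closed point of degree prime to $p$.
\end{proof}

\subsection{From cohomology classes to varieties.}
Let $E$ be a field containing $\mu_p$. By the Norm Residue Isomorphism Theorem \cite{Vo}, the group $H^n(E,\mu_p^{\otimes n})$ is generated by symbols. Let $\theta$ be a non-zero symbol of degree $n \geq 2$. We need two results about it.

\begin{itemize}
\item[(S1)] (Rost; see \cite[Theorem 1.21]{SJ}.) There exists a smooth projective geometrically irreducible $E$-variety $T_\theta$, of dimension $p^{n-1}-1$, with the following properties. The symbol $\theta$ vanishes over $E(T_\theta)$. For every extension $E'/E$ over which $\theta$ vanishes, $(T_\theta)_{E'}$ has a closed point of degree prime to $p$. The number $s_{p^{n-1}-1}(T_\theta)$ is not divisible by $p^2$.

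\item[(S2)] (\cite[Theorem 2.1]{MS}; for $p=2$, see \cite{OVV}.) A class in $H^n(E,\mu_p^{\otimes n})$ that vanishes over every extension over which $\theta$ vanishes, is an integer multiple of $\theta$.
\end{itemize}

By specialisation, $\theta$ vanishes at every point of $T_\theta$. By restriction and corestriction, the degrees of all closed points of $T_\theta$ are then divisible by $p$. For a non-zero symbol $\theta=(a)$ of degree $n=1$, set $T_\theta:=\Spec(E(a^{1/p}))$. Again, this scheme has dimension $p^{n-1}-1$, it has no closed point of degree prime to $p$, and it acquires one wherever $\theta$ vanishes.

The argument for the next Lemma is taken from \cite{OVV}, where $p=2$.

\begin{lem}\label{lemsymbol}
Assume $\mu_p \subset F$. Let $\alpha \in H^n(F,\mu_p^{\otimes n})$ be non-zero, with $n \geq 1$. There is an extension $E/F$, such that $\alpha_E$ is a non-zero symbol.
\end{lem}

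\begin{proof}
For $n=1$, take $E=F$. Let $n \geq 2$. Among all extensions $E/F$ with $\alpha_E \neq 0$, and all ways of writing $\alpha_E=\theta_1+\ldots+\theta_r$ as a sum of symbols, choose one with $r$ minimal. Then $\theta_r \neq 0$. Over an extension of $E$ that kills $\theta_r$, the class $\alpha$ is a sum of $r-1$ symbols, so it vanishes by minimality. By (S2), $\alpha_E$ is a multiple of $\theta_r$, hence a symbol.
\end{proof}

\begin{prop}\label{propinj}
Let $W$ be a smooth projective connected $F$-variety, which is $p$-large. For all $n \leq m$ and $j \in \Z$, the restriction
\[ H^n(F,\mu_p^{\otimes j}) \longrightarrow H^n(F(W),\mu_p^{\otimes j}) \]
is injective.
\end{prop}

\begin{proof}
The case $n=0$ is trivial. Let $n \geq 1$, and suppose that $\alpha$ is a non-zero element of the kernel. It remains non-zero over $F(\mu_p)$, whose degree over $F$ is prime to $p$. Over that field, identify $\mu_p^{\otimes j}$ with $\mu_p^{\otimes n}$. Lemma \ref{lemsymbol} provides an extension $E/F(\mu_p)$, such that $\theta:=\alpha_E$ is a non-zero symbol.

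Let $W_1$ be a $p$-large connected component of $W_E$. It dominates $W$, so that $\theta$ vanishes over $E(W_1)$. Therefore $T_\theta$ has a closed point of degree prime to $p$ over $E(W_1)$. Since
\[ \dim(T_\theta)=p^{n-1}-1<q-1, \]
Lemma \ref{lemsep}, applied over $E$, shows that $T_\theta$ itself has such a point. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{AxTh}.}
By Lemma \ref{lemlarge} and $(\Omega4)$, there is a closed integral subscheme $Z \subset X$ with $\varphi([\tilde Z]) \neq 0$. Let $x$ be its generic point. Then $F(x)=F(\tilde Z)$, and $\tilde Z$ is smooth, projective, connected and $p$-large. Item (2) is Lemma \ref{lemsep}, and the first half of item (1) is Proposition \ref{propinj}.

For every field $E$, the group $H^{n-1}(E,\Q_p/\Z_p(n-1))$ is divisible, by the Norm Residue Isomorphism Theorem. Hence $H^n(E,\mu_p^{\otimes (n-1)})$ is the $p$-torsion subgroup of $H^n(E,\Q_p/\Z_p(n-1))$. A homomorphism between $p$-primary torsion groups is injective as soon as it is injective on $p$-torsion. This proves the second half of item (1). \hfill$\square$

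\section{Proof of Theorem \ref{HullTh}: all primes at once.}\label{secallprimes}

The extension $F(x)/F$ just constructed need not be regular, and it may kill classes at primes other than $p$. Weil restriction repairs the first defect, and a symmetric power repairs the second. In exchange, the point is replaced by a zero-cycle of degree prime to $p$.

\begin{lem}\label{lemstep}
Let $L/F$ be a finite extension, let $p$ be a prime, and let $X$ be a $p$-large projective $L$-scheme. There exists an $m$-faithful extension $K/F$, such that $X_{LK}$ has a closed point of degree prime to $p$.
\end{lem}

\begin{proof}
Choose $Y \to X$, with $Y$ smooth, projective and connected over $L$, and $\varphi([Y]) \neq 0$. Let $L'$ be the algebraic closure of $L$ in $L(Y)$. Denote by $Y'$ the scheme $Y$, viewed as a geometrically connected $L'$-variety. Comparing Chern numbers gives $[Y]=[L':L]\cdot[Y']$. Thus $[L':L]$ is prime to $p$, and $\varphi([Y']) \neq 0$. If $\dim(Y)=0$, take $K=F$. Assume now $\dim(Y)>0$.

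Consider the Weil restriction
\[ Z:=R_{L'/F}(Y'). \]
Over an algebraic closure of $F$, it is the product of the conjugates of $Y'$. It is therefore smooth, projective and geometrically connected, and
\[ \varphi([Z])=\varphi([Y'])^{[L':F]} \neq 0. \]
Pick a closed point $z \in Z$, of degree $\delta$. Set $r:=\delta/(\delta)_p$, and define
\[ K:=F(Z^r)^{S_r}, \]
the function field of the $r$-th symmetric power of $Z$. It is a regular extension of $F$.

The field $K_1:=F(Z^r)^{S_{r-1}}$ is regular over $F$, has degree $r$ over $K$, and contains the function field of the last factor. Hence $Z(K_1)=Y'(L'K_1)$ is non-empty. The degree of $L'K_1$ over $LK$ is $r[L':L]$, which is prime to $p$. This gives the required closed point.

It remains to show that $K/F$ is $m$-faithful. Let $E/F$ be finite, let $\ell$ be a prime, and consider cohomology in degrees at most $m$, with coefficients in $\mu_\ell^{\otimes j}$.

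Assume $\ell=p$. The variety $Z_E^r$ is connected and $p$-large, and its function field contains $EK$. Proposition \ref{propinj} gives the injectivity.

Assume $\ell \neq p$. Over the fixed field of a pro-$\ell$-Sylow subgroup of the absolute Galois group of $E$, the closed points above $z$ have degrees that are powers of $\ell$, with sum $\delta$. The smallest of these degrees divides $\delta$, hence divides $r$. Thus there is a finite extension $E_1/E$ of degree prime to $\ell$, and a closed point of $Z_{E_1}$ whose residue field $E_2$ has degree dividing $r$ over $E_1$. Set
\[ W:=\big(R_{E_2/E_1}(Z_{E_2})\big)^{r/[E_2:E_1]}. \]
This is the twist of $Z^r_{E_1}$ by an $S_r$-torsor. It is smooth, projective and connected, and it dominates the $r$-th symmetric power of $Z_{E_1}$. Hence $E_1K \subset E_1(W)$. Moreover, $W$ has an $E_1$-rational point, so that it is $\ell$-large. Restriction from $E_1$ to $E_1(W)$ is injective, by Proposition \ref{propinj} applied to the prime $\ell$. So is restriction from $E$ to $E_1$. The composite factors through $EK$, which concludes the proof.
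\end{proof}

\begin{lem}\label{lemtower}
Every field $F$ has an $m$-faithful extension $K$ with the following property. For every finite extension $L/K$ and every prime $p$, every $p$-large projective $L$-scheme has a closed point of degree prime to $p$.
\end{lem}

\begin{proof}
An $m$-faithful extension of an $m$-faithful extension is $m$-faithful. So is the union of a chain of $m$-faithful extensions, because Galois cohomology commutes with such unions.

Set $F_0:=F$, and suppose that $F_k$ is constructed. Well-order the isomorphism classes of triples $(L,p,X)$, where $L/F_k$ is finite, $p$ is a prime and $X$ is a $p$-large projective $L$-scheme. Apply Lemma \ref{lemstep} to each of them in turn, after base-change to the field obtained so far, and take unions at limit ordinals. This is legitimate, since largeness is preserved by base-change. One gets an $m$-faithful extension $F_{k+1}/F_k$, such that $X_{LF_{k+1}}$ has a closed point of degree prime to $p$, for each of these triples.

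Let $K$ be the union of the $F_k$. It is $m$-faithful over each $F_k$. Consider a finite extension of $K$, a projective scheme $X$ over it, and a morphism $Y \to X$ from a smooth projective variety with $\varphi([Y]) \neq 0$. All of this data descends to a finite extension of some $F_k$. Hence $X$ has a zero-cycle of degree prime to $p$, and therefore a closed point of degree prime to $p$.
\end{proof}

Let us check that this field $K$ satisfies Theorem \ref{HullTh}. Item (1) follows from Lemma \ref{lemlarge}.

For item (2), let $p$ be a prime, and let $L/K$ be a finite extension containing $\mu_p$. Suppose that $\theta$ is a non-zero symbol of degree $m+1$ over $L$. The variety $T_\theta$ has dimension $p^m-1$. By (S1) and Lemma \ref{lemgenus}(3), it is $p$-large. It thus has a closed point of degree prime to $p$, which is impossible. Since symbols generate, $H^{m+1}(L,\Z/p)=0$ for all such $L$. Passing to the limit, the same vanishing holds for a pro-$p$-Sylow subgroup of the absolute Galois group of $K$. Therefore $\cd_p(K) \leq m$. \hfill$\square$

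\section{What next?}\label{secnext}

\subsection{One point for all primes.}

\begin{qu}\label{quall}
Let $X$ be a hypersurface over $F$, of degree $d$ in more than $d^m$ variables. Is there a point $x \in X$, such that $F(x)/F$ is regular, and such that item (1) of Theorem \ref{AxTh} holds for all primes $p$?
\end{qu}

For $m=1$ the answer is yes, by \cite{Ko}. Our method gives no access to this Question, because the subvariety chosen by the Honda genus depends on $p$. Here is some evidence for $m=2$, obtained by another method.

\begin{prop}
Assume that $F$ contains $\overline\Q$. Then $F$ has a regular extension $K$, which is $C_2$, and such that $\Br(F) \to \Br(K)$ is injective. Consequently, Question \ref{quall} has a positive answer over $F$, for $m=2$.
\end{prop}

\begin{proof}
Assume first that $F=\overline\Q(B)$, with $B$ smooth and projective. Replacing $B$ by $B \times \P^3$, we may assume $\dim(B) \geq 3$. Let $S \subset B_\C$ be a very general complete intersection surface of high degrees. By the Noether--Lefschetz theorem \cite{Mo}, restriction $\Pic(B_\C) \to \Pic(S)$ is bijective. The surface $S$ lies in no proper subvariety defined over $\overline\Q$, so that $F$ embeds in the $C_2$ field $K:=\C(S)$. By Bertini's theorem, each of the countably many irreducible finite covers of $B$ stays irreducible over $S$. Hence $K/F$ is regular.

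Let $\alpha \in \Br(F)$ be non-zero. Suppose that it has a non-zero residue along a prime divisor $D \subset B$. Then $S$ meets $D_\C$ generically transversally, along an irreducible curve. By Bertini's theorem again, the cyclic cover of $D$ given by the residue stays irreducible over that curve. Thus $\alpha_K$ has a non-zero residue.

Otherwise, $\alpha$ belongs to $\Br(B) \subset \Br(B_\C)$. Say it is killed by $e \geq 1$. The map $H^2(B_\C,\mu_e) \to H^2(S,\mu_e)$ is injective by the weak Lefschetz theorem, and the Picard groups agree. The Kummer sequence shows that $\alpha$ is non-zero in $\Br(S) \subset \Br(K)$.

In general, write $F$ as the directed union of its finitely generated subextensions $F_\lambda/\overline\Q$, and construct $K_\lambda/F_\lambda$ as above. Let $K$ be the ultraproduct of the $K_\lambda$, for an ultrafilter that contains all the sets $\{\lambda : \lambda \geq \lambda_0\}$. It is a $C_2$ field containing $F$. An $F$-scheme of finite type with a $K$-point has a $K_\lambda$-point, for some $\lambda$ such that it is defined over $F_\lambda$. Applying this to finite schemes and to Severi--Brauer varieties, one sees that $K/F$ is regular and that $\Br(F) \to \Br(K)$ is injective.

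For the last assertion, take for $x$ the image of a $K$-point of $X$.
\end{proof}

\subsection{Serre's question.}

\begin{qu}
Let $p$ be odd. Is the exponent $m$ in \eqref{bound} optimal for item (1) of Theorem \ref{AxTh}?
\end{qu}

The Appendix gives a positive answer for $m \leq 2$, and for $p=m=3$. In general, Krashen and Matzri \cite{KM} bound the cohomological dimension of $C_r$ fields by means of forms of degree $p$, whose zeros split a given symbol. For $p$ large and $m \geq 3$, these forms have far fewer than $p^m$ variables.

Suppose that, for some $p$ and $m$, item (1) held for all hypersurfaces of degree $d$ in more than $d^{m-1}$ variables. Start from a field with a non-zero mod $p$ class of degree $m$, and adjoin such points repeatedly. The result would be a $C_{m-1}$ field of cohomological dimension at least $m$, and Serre's question would have a negative answer.

\section*{Appendix: sharpness of the bound.}

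Assume that $p=2$, or that $m \leq 2$, or that $p=m=3$. Let $F$ be a field containing $\mu_p$, with a non-zero symbol $\theta=(a_1,\ldots,a_m)$. In each case there is a form $\nu$ over $F$, of degree $p$ in $p^m$ variables, which is anisotropic over every extension $E/F$ such that $\theta_E \neq 0$.
\begin{itemize}
\item For $p=2$, it is the Pfister form $\langle\!\langle a_1,\ldots,a_m \rangle\!\rangle$.
\item For $m=1$, it is the norm form of $F(a_1^{1/p})/F$.
\item For $m=2$, it is the reduced norm of the symbol algebra $D=(a_1,a_2)$.
\item For $p=m=3$, it is the norm of the first Tits construction $J(D,a_3)$. This form is isotropic only if $a_3$ is a reduced norm from $D$ \cite[\S 39]{KMRT}, in which case $\theta$ vanishes.
\end{itemize}

Let $\nu_0$ be the linear form in one variable. Define $\nu_{k+1}$ by substituting, into $\nu$, copies of $\nu_k$ in $p^m$ disjoint sets of variables. Then $\nu_k$ has degree $p^k$ and $p^{km}$ variables, and it is anisotropic wherever $\nu$ is.

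Let now $d_1,\ldots,d_s$ be arbitrary degrees, and write $d_i=p^{v_i}d_i'$ with $d_i'$ prime to $p$. Consider the forms $(\nu_{v_i})^{d_i'}$, in disjoint sets of variables. They have degrees $d_1,\ldots,d_s$, and the total number of variables is
\[ N=(d_1)_p^m+\ldots+(d_s)_p^m. \]
They have no common non-trivial zero over any field in which $\theta$ survives. In other words, $\theta$ vanishes at every point of their zero scheme. In these three cases, the bound \eqref{bound} of Theorem \ref{AxTh} is therefore optimal, for every choice of degrees.

\end{document}
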